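\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Fb}{\mathbf F}
\newcommand{\Bb}{\mathbf B}
\newcommand{\DF}{\mathfrak D}
\newcommand{\PF}{\mathfrak P}
\newcommand{\QF}{\mathfrak Q}
\newcommand{\Qa}{\overline{\mathfrak Q}}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Paramagnetic inequality]{On the Paramagnetic Inequality
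for the Pauli Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Pauli operator in $\R^n$, $n\ge2$, with a variable
magnetic field, abelian or not, and with no electric potential. We
prove that the field can only increase the trace of a convex
decreasing function of the operator. For the exponential function
this is the potential-free case of the paramagnetic conjecture of
Hogreve, Schrader and Seiler. For Riesz means it shows that no
bounded magnetic field raises the ground state energy of the ideal
electron gas.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares the spectrum of the Pauli operator in a variable
magnetic field with the spectrum of the free operator, in any
dimension $n\ge2$.

For a particle without spin the direction of such a comparison is
well understood: a magnetic field raises the ground state energy and
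lowers the partition function, see \cite{Si}. The spin acts in the
opposite direction. For a weak constant field it prevails, since the
Pauli paramagnetism of the electron gas is three times as large as
its Landau diamagnetism.

It is natural to ask whether the spin prevails for every field. In
1978 Hogreve, Schrader and Seiler \cite{HSS}, motivated by the spinor
determinant in an external Yang--Mills field, conjectured that it
does. For the ground state energy in the presence of an electric
potential this was proved by Lieb for constant fields (see
\cite{AHS}), and by Avron and Seiler \cite{ASe} for some other fields.
Avron and Simon \cite{ASi} then found a counterexample, in which the
particle is confined and feels the field through the Aharonov--Bohm
effect. Their example says nothing about the case without electric
potential, which is the case relevant to the determinant. Here the
question is whether
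\begin{equation}\label{1:HSS}
\Tr\big(f(\PF)-f(\PF^\circ)\big)\ge0
\end{equation}
for $f(\mu)=e^{-t\mu}$, where $\PF$ and $\PF^\circ$ are the Pauli
operators with and without the field.

As far as we know, this question has remained open. Brydges,
Fr\"ohlich and Seiler \cite{BFS} used reflection positivity to prove
the corresponding inequality for the determinant on a lattice, and
Lieb's flux phase theorem \cite{Li} is of a similar nature. Such
results concern particular averages over $t$ and do not give
\eqref{1:HSS} for any single $t$. Vafa and Witten \cite{VW} obtained
bounds for the eigenvalues of the Dirac operator which are uniform in
the field and have the correct order of growth, but not the free
constant.

A harder question concerns the Fermi gas at zero temperature. It
corresponds to the Riesz function $f(\mu)=(\lambda-\mu)_+$, which is
not a positive superposition of exponentials, so heat kernel methods
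do not apply. The same difficulty is familiar in the spinless case,
where sharp upper bounds for Riesz means were obtained by special
methods: in \cite{LW} for general fields and orders at least $3/2$,
and in \cite{ELV,FLW} for constant fields.

We answer both questions affirmatively. We prove \eqref{1:HSS} for
all smooth compactly supported fields and all convex rapidly
decreasing $f$. For bounded fields, in particular for periodic and
random ones, we prove the same inequality per unit volume, for all
convex $f$ tending to zero, the Riesz function included. The results
hold in every dimension and for matrix-valued potentials. In the
plane they are sharp, and they fail for Riesz means of order less
than one.

In the plane we use creation and annihilation operators, as in
the work of Rozenblum and Tashchiyan \cite{RT}
on the perturbed Landau Hamiltonian, which builds on Iwatsuka
\cite{Iw}. For a variable field the creation and annihilation
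operators no longer satisfy the Heisenberg relations. They still
factorize the Pauli operator, however, and they can be moved through
its resolvents. In \cite{RT} such commutations, followed by a contour
integration, produce approximate spectral projections. We apply
similar operations to a certain product of $n$ resolvents and obtain
a quantity that does not depend on the field at all. We then show
that this quantity is a lower bound for the Riesz mean.

Two other ideas are borrowed. The field-independent quantity is a
resolvent form of Quillen's Chern character \cite{Q}, and the use of
topological invariants for lower bounds on the density of Dirac
eigenvalues goes back to \cite{VW}. Our estimate for products of
resolvents is based on separating the eigenvalues of a matrix pencil
between two half-planes. Arguments of this kind appear in Stahl's
proof of the BMV conjecture \cite{St} and in the papers of Frenkel
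\cite{Fr} and Hein\"avaara \cite{He}; the estimate was suggested by
\cite{He}. We give full proofs of both ingredients.

Section~2 introduces the operators and their local densities of
states. In Section~3 we compute the field-independent trace in a
finite-dimensional model, and in Section~4 we estimate it by the Riesz
mean. Section~5 carries the result over to periodic potentials. The
main theorems are in Section~6. Two technical lemmas are proved in the
last section.

We suppose throughout that the potential is smooth and the field is
bounded. No smallness, sign or flux condition is imposed.

\section{Pauli and Dirac operators}

Fix Hermitian matrices $\gamma_1,\dots,\gamma_n$ of size
$s=2^{[n/2]}$ with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$.
The unitary matrix $\Gamma=\gamma_n\cdots\gamma_1$ satisfies
\begin{equation}\label{2:Gamma}
\Gamma\gamma_j=(-1)^{n-1}\gamma_j\Gamma,\qquad
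\Gamma\gamma_{\tau(1)}\cdots\gamma_{\tau(n)}=\sgn\tau
\end{equation}
for any permutation $\tau$.

A potential $\Ab=(A_1,\dots,A_n)$ consists of smooth functions on
$\R^n$ whose values are Hermitian $r\times r$ matrices. The usual
magnetic case is $r=1$. We put $\Pi_j=-i\partial_j-A_j$. The field
$\Fb$ has components
\[
F_{jk}=-i[\Pi_j,\Pi_k]=\partial_jA_k-\partial_kA_j-i[A_j,A_k].
\]
The Dirac and Pauli operators in $L_2(\R^n;\C^s\otimes\C^r)$ are
\begin{equation}\label{2:Pauli}
\DF=\sum_j\gamma_j\Pi_j,\qquad
\PF=\DF^2=\sum_j\Pi_j^2+i\sum_{j<k}\gamma_j\gamma_kF_{jk}.
\end{equation}
Both are essentially self-adjoint on $C_0^\infty$, and the group
$e^{it\DF}$ has unit speed of propagation \cite{Ch}. The superscript
$\circ$ will refer to the case $\Ab=0$.

In the plane we take for $\gamma_1,\gamma_2$ the first two Pauli
matrices. Then $\DF$ consists of the annihilation operator
$\QF=\Pi_1+i\Pi_2$ and the creation operator $\Qa=\Pi_1-i\Pi_2$:
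\[
\DF=\begin{pmatrix}0&\Qa\\ \QF&0\end{pmatrix},\qquad
\PF=\begin{pmatrix}\Qa\QF&0\\0&\QF\Qa\end{pmatrix},\qquad
[\QF,\Qa]=2F_{12}.
\]
In higher dimensions $\DF$ plays the part of this pair.

For continuous, sufficiently fast decaying $f$, the operator $f(\PF)$
has a continuous kernel, and
\[
\varrho_\Ab(f;x):=\tr f(\PF)(x,x)=\int f(\mu)\,d\varrho_{\Ab,x}(\mu)
\]
with a positive measure $\varrho_{\Ab,x}$ on $[0,\infty)$, the local
density of states. The last integral defines $\varrho_\Ab(f;x)$ for
any measurable $f\ge0$. Without the field we have
\[
\varrho^\circ(f)=rs\,(2\pi)^{-n}\int_{\R^n}f(|\xi|^2)\,d\xi .
\]

The local density of states is gauge invariant and covariant under
translations. It is also covariant under the reflection
$x_j\mapsto-x_j$, when $\Ab$ is transformed as a 1-form. Indeed, this
reflection turns $\DF$ into $-\gamma_j\DF\gamma_j$, and hence $\PF$
into $\gamma_j\PF\gamma_j$.

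We call $f$ \emph{rapidly decreasing} if it is the restriction to
$[0,\infty)$ of a Schwartz function. The following lemma is proved in
Section~7.

\begin{lemma}\label{2:local}
Let the fields of $\Ab$ and $\Ab'$ have all components bounded in
norm by $b$.
\begin{enumerate}
\item For all $x$, $\int(1+\mu)^{-n}d\varrho_{\Ab,x}(\mu)\le C(n,r,b)$.
\item Let $f$ be rapidly decreasing. If $\Ab$ and $\Ab'$ are gauge
equivalent in the ball with center $x$ and radius $\rho\ge1$, then for
any $k$
\[
|\varrho_\Ab(f;x)-\varrho_{\Ab'}(f;x)|\le C(n,r,b,f,k)\,\rho^{-k}.
\]
\end{enumerate}
\end{lemma}

We denote by $\Kc$ the class of continuous convex functions on
$[0,\infty)$ that tend to zero at infinity. Each $f\in\Kc$ is a
superposition of Riesz functions:
\begin{equation}\label{2:superp}
f=\int_{(0,\infty)} f_\lambda\,dm(\lambda),\qquad
f_\lambda(\mu)=(\lambda-\mu)_+,
\end{equation}
where $m=f''$ is a positive measure.

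\section{Commutation of resolvents}

In this section and the next one we replace $\Pi_1,\dots,\Pi_n$ by
arbitrary Hermitian $N\times N$ matrices $X_1,\dots,X_n$. Nothing is
assumed about their commutators. For $\xi\in\R^n$ and
$\zeta\in\C\setminus[0,\infty)$ we set
\[
D(\xi)=\sum_j\gamma_j\otimes(X_j+\xi_j),\qquad P(\xi)=D(\xi)^2,\qquad
R=(P(\xi)-\zeta)^{-1}.
\]
The parameter $\xi$ will later become the quasi-momentum. Note that
\begin{equation}\label{3:decay}
\|R\|=O(|\xi|^{-2}),\qquad |\xi|\to\infty,
\end{equation}
uniformly for bounded $\zeta$ and bounded $X_j$. Our main object is
\begin{equation}\label{3:W}
W(\xi,\zeta)=\frac1{n!}\sum_\tau\sgn\tau\;
\Tr\big(\Gamma R\gamma_{\tau(1)}R\gamma_{\tau(2)}\cdots
R\gamma_{\tau(n)}\big).
\end{equation}

\begin{proposition}\label{3:identity}
For any $X_1,\dots,X_n$ and $\zeta\in\C\setminus[0,\infty)$,
\begin{equation}\label{3:main}
\int_{\R^n}W(\xi,\zeta)\,d\xi
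=Ns\int_{\R^n}(|\xi|^2-\zeta)^{-n}d\xi.
\end{equation}
\end{proposition}

\begin{proof}
We begin with $n=2$, where the mechanism is easiest to see. Put
$\eta=\xi_1+i\xi_2$, $Q=X_1+iX_2+\eta$, and
\[
R_-=(Q^*Q-\zeta)^{-1},\qquad R_+=(QQ^*-\zeta)^{-1}.
\]
Then $W=2\Tr R_-R_+$. Moving $Q$ through the resolvent, as in
\cite[Section~4]{RT}, we get $QR_-Q^*=R_+QQ^*=1+\zeta R_+$. Therefore
\[
\frac{\partial}{\partial\bar\eta}\Tr(R_-Q^*)
=\Tr R_-(1-QR_-Q^*)=-\zeta\Tr R_-R_+ .
\]
At infinity $\Tr(R_-Q^*)=N\eta^{-1}+O(|\eta|^{-2})$. By Green's
formula, $\int\Tr R_-R_+\,d\xi=-\pi N/\zeta$, which is
\eqref{3:main}. (This identity is also known in the theory of the
Brown measure, see \cite{HaS}.)

For general $n$ the commutations are best recorded with differential
forms. Consider the family
$D=\sum\gamma_j\otimes(tX_j+\xi_j)$ on $[0,1]\times\R^n\ni(t,\xi)$,
with $R=(D^2-\zeta)^{-1}$, and set
\[
\theta=R\,dD,\qquad \omega=\Tr(\Gamma\theta^n).
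\]
Here $\theta$ is a matrix-valued 1-form and all products are exterior.
We claim that $\omega$ is closed.

We have $dR=-R(dD\,D+D\,dD)R$, and $D$ commutes with $R$. Hence
$d\theta=-\theta D\theta-D\theta^2$. With
$S_k=\theta^kD\theta^{n+1-k}$ this gives a telescoping sum,
\[
d(\theta^n)=-\sum_{k=0}^{n-1}(-1)^k(S_{k+1}+S_k)
=-S_0-(-1)^{n-1}S_n .
\]
By \eqref{2:Gamma}, $\Gamma$ commutes with $R$, and its passage
through $D$ or $\theta$ produces the factor $(-1)^{n-1}$. In
$\Tr(\Gamma S_n)=\Tr(\Gamma\theta^nD\theta)$ we move the last $\theta$
to the front. This produces $(-1)^n$, from the degrees of the forms,
and $(-1)^{n-1}$, from $\Gamma$. Then we move $D$ to the front:
\[
\Tr(\Gamma S_n)=-\Tr(\Gamma\theta^{n+1}D)
=-(-1)^{n-1}\Tr(\Gamma S_0).
\]
The two terms cancel, and $d\omega=0$.

Now apply Stokes' formula in $[0,1]\times\{|\xi|\le\rho\}$. By
\eqref{3:decay}, the lateral boundary contributes $O(\rho^{-n-1})$. So
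the integrals of $\omega$ over $\{t=1\}$ and $\{t=0\}$ are equal. For
$t=1$ the form is $n!\,W\,d\xi$. For $t=0$ the resolvent is the scalar
$(|\xi|^2-\zeta)^{-1}$, and by \eqref{2:Gamma} the form is
$n!\,Ns\,(|\xi|^2-\zeta)^{-n}d\xi$.
\end{proof}

Next we integrate over a contour. For $\lambda>0$ put
\begin{equation}\label{3:w}
w(\xi,\lambda)=\frac1{2\pi i\,n}
\oint_{|z-\lambda|=\lambda}z^n\,W(\xi,\lambda-z)\,dz .
\end{equation}

\begin{corollary}\label{3:cor}
For any $\lambda>0$,
\[
\int_{\R^n}w(\xi,\lambda)\,d\xi
=Ns\int_{\R^n}(\lambda-|\xi|^2)_+\,d\xi.
\]
\end{corollary}

\begin{proof}
On the contour the point $\zeta=\lambda-z$ satisfies $|\zeta|=\lambda$,
whence $\dist(\zeta,[0,\infty))\ge|z|/2$. Thus $|z^nW|\le2^nNs$.
Together with \eqref{3:decay}, this allows us to change the order of
integration. By Proposition~\ref{3:identity}, $\int w\,d\xi$ does not
depend on the matrices $X_j$. For $X_j=0$ the integrand in \eqref{3:w}
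is $Ns\,z^n(z-c)^{-n}$, with $c=\lambda-|\xi|^2$. For $c\neq0$ the
residue theorem gives $w=Ns\,c_+$.
\end{proof}

\section{Estimates for products of resolvents}

We are going to compare $w(\xi,\lambda)$ with
$\Tr(\lambda-P(\xi))_+$. An estimate of the resolvents in norm would
lose the constant, so we use a function-theoretic argument.

Let $C$ be an invertible Hermitian matrix and $G(z)=(z-C)^{-1}$. Let
$\Cc$ be a positively oriented contour which has the positive
eigenvalues of $C$ inside and the negative ones outside.

\begin{proposition}\label{4:Herglotz}
For any matrix $K$ with $\|K\|\le1$ and any $k\ge1$,
\begin{equation}\label{4:ck}
\Big|\frac1{2\pi i\,k}\oint_\Cc z^k\,\Tr\big(G(z)K\big)^k\,dz\Big|
\le\Tr C_+ .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{The function $\varphi$.} Let $M$ be a matrix with
$\Re M=\frac12(M+M^*)>0$. Then $MC$ has no eigenvalues on the
imaginary axis. Indeed, if $MCv=zv$, $v\ne0$, then $u=Cv\neq0$ and
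\[
(Mu,u)=z\,(v,Cv).
\]
The left-hand side has positive real part and $(v,Cv)$ is real, so
$\Re z\ne0$.

Denote by $\varphi(M)$ the sum of the eigenvalues of $MC$ in the right
half-plane, counted with algebraic multiplicity. No eigenvalue can
enter or leave this half-plane as $M$ varies, so $\varphi$ is
holomorphic in $M$. Moreover,
\[
\Re\varphi(M)\ge0,\qquad \varphi(uM)=u\varphi(M)\quad(u>0),\qquad
\varphi(1)=\Tr C_+ .
\]

\textbf{A lower bound.} We claim that
\begin{equation}\label{4:half}
\Re\varphi(M)\ge\tfrac12\Tr C_+\qquad\text{if }\ \Re M\ge\tfrac12 .
\end{equation}
Put $M'=M-\frac12$. The function $h(u)=\Re\varphi(u+M')$ is harmonic
and non-negative in the half-plane $\Re u>0$. By the Poisson
representation, $h(u)/u$ is non-increasing on the positive semi-axis.
As $u\to+\infty$,
\[
h(u)/u=\Re\varphi(1+M'/u)\to\Tr C_+ .
\]
Hence $h(\frac12)\ge\frac12\Tr C_+$, which is \eqref{4:half}.

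\textbf{Taylor coefficients.} For $|y|<1$ let $M(y)=(1-yK)^{-1}$. If
$v=(1-yK)u$, then
\[
2\Re(M(y)v,v)-\|v\|^2=\|u\|^2-\|yKu\|^2\ge0,
\]
so $\Re M(y)\ge\frac12$. The function
$g(y)=\varphi(M(y))=\sum_{k\ge0}c_ky^k$ is holomorphic in the unit
disk, and $c_0=\Tr C_+$. By \eqref{4:half}, $g-c_0/2$ has non-negative
real part, and its value at zero is $c_0/2$. Carath\'eodory's
inequality for the coefficients of such functions gives
\[
|c_k|\le c_0,\qquad k\ge1.
\]

It remains to compute $c_k$. The eigenvalues of $M(y)C$ are the zeros
of
\[
\det\big(z(1-yK)-C\big)=\det(z-C)\,\det\big(1-yzG(z)K\big).
\]
For small $y$, the zeros in the right half-plane are exactly those
inside $\Cc$. The argument principle and an integration by parts give
\begin{align*}
g(y)&=\Tr C_+-\frac1{2\pi i}\oint_\Cc
\log\det\big(1-yzG(z)K\big)\,dz\\
&=\Tr C_++\sum_{k\ge1}\frac{y^k}{2\pi i\,k}
\oint_\Cc z^k\,\Tr\big(G(z)K\big)^k\,dz .
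\end{align*}
So the left-hand side of \eqref{4:ck} is $|c_k|$.
\end{proof}

\begin{corollary}\label{4:multi}
For any unitary matrices $U_1,\dots,U_n$,
\[
\Big|\frac1{2\pi i\,n}\oint_\Cc z^n\,
\Tr\big(G(z)U_1\cdots G(z)U_n\big)\,dz\Big|\le\Tr C_+ .
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{4:Herglotz}, with $k=n$, to the direct sum of
$n$ copies of $C$. For $K$ take the unitary block matrix whose only
non-zero blocks are $K_{j,j+1}=U_j$, with indices modulo $n$. By the
cyclicity of the trace, the two sides of \eqref{4:ck} are $n$ times
the two sides of the required inequality.
\end{proof}

Now we can prove the paramagnetic inequality for the model.

\begin{theorem}\label{4:matrix}
For any Hermitian $N\times N$ matrices $X_1,\dots,X_n$ and $\lambda>0$,
\[
\int_{\R^n}\Tr(\lambda-P(\xi))_+\,d\xi\ge
Ns\int_{\R^n}(\lambda-|\xi|^2)_+\,d\xi .
\]
\end{theorem}

\begin{proof}
The determinant of $C=\lambda-P(\xi)$ is a non-zero polynomial in
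$\xi$, so $C$ is invertible for almost all $\xi$. Since $C\le\lambda$,
the circle in \eqref{3:w} can be taken as $\Cc$. For $\zeta=\lambda-z$
we have $R=G(z)$. Each trace in \eqref{3:W} has the form considered in
Corollary~\ref{4:multi}, with $U_j=\gamma_{\tau(j)}$ for $j<n$ and
$U_n=\gamma_{\tau(n)}\Gamma$. Therefore
\[
|w(\xi,\lambda)|\le\Tr(\lambda-P(\xi))_+
\]
almost everywhere. We integrate in $\xi$ and use
Corollary~\ref{3:cor}.
\end{proof}

\section{Periodic potentials}

In this section the potential $\Ab$ itself is periodic, with period
$\ell$ in each variable. Put $h=2\pi/\ell$ and $\Bc=[0,h)^n$. On the
torus $\R^n/\ell\Z^n$ we consider the Floquet operators
\[
\DF(\xi)=\sum_j\gamma_j(\Pi_j+\xi_j),\qquad \PF(\xi)=\DF(\xi)^2 .
\]
The Floquet decomposition gives
\begin{equation}\label{5:Floquet}
\int_{[0,\ell]^n}\varrho_\Ab(f;x)\,dx
=h^{-n}\int_\Bc\Tr f(\PF(\xi))\,d\xi .
\end{equation}

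For a finite set $Z\subset\Z^n$ let $E_Z$ be the orthogonal projection
onto the functions whose Fourier series contain only the exponentials
$e^{ihl\cdot x}$, $l\in Z$. For fixed $\lambda>0$ put
\[
T(\xi,Z)=\Tr\big(\lambda-(E_Z\DF(\xi)E_Z)^2\big)_+,
\]
the trace being taken in the range of $E_Z$. We write
$Z_p=\{l\in\Z^n:\max_j|l_j|\le p\}$.

A truncation of a Dirac operator may create spurious eigenvalues near
zero. The next lemma, proved in Section~7, controls this effect.

\begin{lemma}\label{5:trunc}
There exist $p_0$ and $C$, depending only on $\Ab$, $\ell$ and
$\lambda$, such that the following holds for all $\xi\in\Bc$.
\begin{enumerate}
\item $T(\xi,Z)\le C$ for any $Z$, and $T(\xi,Z)=0$ if
$Z\cap Z_{p_0}=\emptyset$.
\item If $Z\supset Z_p$, $p\ge1$, then
$T(\xi,Z)\le\Tr(\lambda-\PF(\xi))_++Cp^{-2}$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{5:periodic}
For any smooth $\ell$-periodic potential $\Ab$ and any $f\in\Kc$,
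\[
\int_{[0,\ell]^n}\varrho_\Ab(f;x)\,dx\ge\ell^n\varrho^\circ(f).
\]
\end{theorem}

\begin{proof}
By \eqref{2:superp}, it suffices to consider $f=f_\lambda$. Let $X_j$
be the compression of $\Pi_j$ to the $\C^r$-valued trigonometric
polynomials with frequencies in $Z_m$. Here $N=r(2m+1)^n$. For
$\xi\in\Bc$ and $l\in\Z^n$, the multiplication by $e^{ihl\cdot x}$
transforms the matrix $D(\xi+hl)$ into the compression of $\DF(\xi)$
to the range of $E_{Z_m+l}$. So Theorem~\ref{4:matrix} reads
\begin{equation}\label{5:sum}
\sum_{l\in\Z^n}\int_\Bc T(\xi,Z_m+l)\,d\xi\ge
rs\,(2m+1)^n\int_{\R^n}(\lambda-|\xi|^2)_+\,d\xi .
\end{equation}

Fix $p\ge1$ and let $m>p$. For $l\in Z_{m-p}$ the set $Z_m+l$ contains
$Z_p$, and part (2) of Lemma~\ref{5:trunc} applies. For
$l\notin Z_{m+p_0}$ the term in \eqref{5:sum} vanishes. The remaining
terms are bounded, and there are $O(m^{n-1})$ of them. We divide by
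$(2m+1)^n$, let $m\to\infty$, and then let $p\to\infty$. This gives
\[
\int_\Bc\Tr(\lambda-\PF(\xi))_+\,d\xi\ge
rs\int_{\R^n}(\lambda-|\xi|^2)_+\,d\xi
=(2\pi)^n\varrho^\circ(f_\lambda).
\]
By \eqref{5:Floquet}, this is the required inequality.
\end{proof}

\section{The paramagnetic inequality}

A periodic potential has zero mean flux, so a general field cannot be
made periodic by merely repeating a piece of it. We use reflections
instead.

Let $\Omega_L=[-L/2,L/2]^n$, $L\ge4$. Denote by $\sigma_0$ the
$2L$-periodic function equal to $t$ on $[-L/2,L/2]$ and to $L-t$ on
$[L/2,3L/2]$. Let $\sigma$ be its convolution with a smooth, even,
non-negative function with integral $1$ and support in $(-1,1)$. Then
$|\sigma'|\le1$ and $|\sigma-\sigma_0|\le1$. Moreover,
$\sigma=\sigma_0$ at distance at least $1$ from the corner points of
$\sigma_0$. Put
\[
\phi(x)=(\sigma(x_1),\dots,\sigma(x_n)),\qquad
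\phi_0(x)=(\sigma_0(x_1),\dots,\sigma_0(x_n)).
\]

The \emph{folded} potential $\tilde\Ab=\phi^*\Ab$ and its field are
\begin{equation}\label{6:fold}
\tilde A_j(x)=\sigma'(x_j)A_j(\phi(x)),\qquad
\tilde F_{jk}(x)=\sigma'(x_j)\sigma'(x_k)F_{jk}(\phi(x)).
\end{equation}
So $\tilde\Ab$ is smooth and $2L$-periodic, and its field obeys the
same bound as $\Fb$.

The cell $[-L/2,3L/2]^n$ consists of $2^n$ cubes. The map $\phi_0$
takes each of them onto $\Omega_L$ by a composition of translations
and coordinate reflections. For a rapidly decreasing $f\in\Kc$ put
\[
\delta(x)=\varrho_{\tilde\Ab}(f;x)-\varrho_\Ab(f;\phi_0(x)).
\]
Theorem~\ref{5:periodic}, applied to $\tilde\Ab$, gives
\begin{equation}\label{6:basic}
\int_{\Omega_L}\big(\varrho_\Ab(f;x)-\varrho^\circ(f)\big)\,dx\ge
-2^{-n}\int_{[-L/2,3L/2]^n}|\delta(x)|\,dx .
\end{equation}
In each of the cubes $\phi=\phi_0$ outside the unit neighborhood of
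the boundary. By the covariance of the local density of states and
Lemma~\ref{2:local}, for any $k$,
\begin{equation}\label{6:delta}
|\delta(x)|\le C_k\big(1+\dist(\phi_0(x),\partial\Omega_L)\big)^{-k},
\end{equation}
with $C_k$ independent of $L$.

\subsection{Bounded fields}

\begin{theorem}\label{6:bounded}
Let $\Ab$ be a smooth potential with bounded field. Then for any
$f\in\Kc$,
\begin{equation}\label{6:liminf}
\liminf_{L\to\infty}L^{-n}\int_{\Omega_L}\varrho_\Ab(f;x)\,dx\ge
\varrho^\circ(f).
\end{equation}
If, in addition, $f$ is rapidly decreasing, then for $L\ge4$
\begin{equation}\label{6:finite}
\int_{\Omega_L}\varrho_\Ab(f;x)\,dx\ge L^n\varrho^\circ(f)-CL^{n-1},
\end{equation}
where $C$ depends only on $n$, $r$, $f$ and the bound for the field.
\end{theorem}

\begin{proof}
The estimate \eqref{6:finite} follows from \eqref{6:basic} and
\eqref{6:delta} with $k=2$.

Next take $f=f_\lambda$. Mollifying $(\lambda-\mu)_+$ at scale
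$\epsilon<1$, we get a rapidly decreasing $f^\epsilon\in\Kc$ which
vanishes for $\mu>\lambda+1$ and satisfies
$|f^\epsilon-f_\lambda|\le\epsilon$. By part (1) of
Lemma~\ref{2:local}, the replacement of $f_\lambda$ by $f^\epsilon$
changes both sides of \eqref{6:liminf} by $O(\epsilon)$. So
\eqref{6:liminf} holds for $f_\lambda$. For general $f\in\Kc$ it
follows from \eqref{2:superp} and Fatou's lemma.
\end{proof}

Suppose that the measures $L^{-n}\int_{\Omega_L}\varrho_{\Ab,x}\,dx$
converge vaguely on $[0,\infty)$ to a measure $\varrho$, the density
of states. For $r=1$ this is so for periodic fields with any flux, and
almost surely for ergodic random fields. The ideal Fermi gas with
particle density $\nu$ then has the following ground state energy per
unit volume:
\[
e(\nu)=\sup_{\lambda>0}\big(\lambda\nu-\varrho(f_\lambda)\big).
\]
At temperature $\beta^{-1}$ and chemical potential $\lambda$ its
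pressure is
\[
p(\beta,\lambda)=\beta^{-1}\int\log\big(1+e^{\beta(\lambda-\mu)}\big)\,
d\varrho(\mu).
\]

\begin{corollary}\label{6:gas}
If the field is bounded and the density of states exists, then
$\varrho(f)\ge\varrho^\circ(f)$ for all $f\in\Kc$. In particular, for
all values of the parameters,
\[
e(\nu)\le e^\circ(\nu),\qquad p(\beta,\lambda)\ge p^\circ(\beta,\lambda),
\]
and for $\lambda>0$
\begin{equation}\label{6:count}
\varrho\big([0,\lambda)\big)\ge\frac2{n+2}\,
\varrho^\circ\big([0,\lambda)\big).
\end{equation}
\end{corollary}

\begin{proof}
The function $f_\lambda$ is continuous and compactly supported, so
\eqref{6:liminf} gives $\varrho(f_\lambda)\ge\varrho^\circ(f_\lambda)$.
This proves the inequality for the energy and, by \eqref{2:superp},
the inequality for all $f\in\Kc$. The integrand in the pressure
belongs to $\Kc$. Finally,
\[
\lambda\,\varrho\big([0,\lambda)\big)\ge\varrho(f_\lambda)\ge
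\varrho^\circ(f_\lambda)
=\frac{2\lambda}{n+2}\,\varrho^\circ\big([0,\lambda)\big).\qedhere
\]
\end{proof}

\subsection{Compactly supported fields}

Now let $\Fb$ have compact support. In any ball that does not meet
this support, $\Ab$ is gauge equivalent to zero. By
Lemma~\ref{2:local}, for rapidly decreasing $f$ the integral
\begin{equation}\label{6:rel}
\Tr\big(f(\PF)-f(\PF^\circ)\big):=
\int_{\R^n}\big(\varrho_\Ab(f;x)-\varrho^\circ(f)\big)\,dx
\end{equation}
converges absolutely. If the difference $f(\PF)-f(\PF^\circ)$ is of
trace class, as it is for $\Ab\in C_0^\infty$, then \eqref{6:rel} is
its usual trace. The definition also covers planar fields with
non-zero total flux.

\begin{theorem}\label{6:compact}
Let $\Ab$ be a smooth potential with compactly supported field. Then
$\Tr(f(\PF)-f(\PF^\circ))\ge0$ for any rapidly decreasing $f\in\Kc$.
In particular,
\begin{equation}\label{6:heat}
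\Tr\big(e^{-t\PF}-e^{-t\PF^\circ}\big)\ge0\qquad\text{for all }t>0 .
\end{equation}
\end{theorem}

\begin{proof}
Take $L\ge16$ so large that the support of $\Fb$ lies in
$\Omega_{L/4}$. If $\phi_0(x)\in\Omega_{L/2}$, then
$|\delta(x)|=O(L^{-k})$ by \eqref{6:delta}.

Let $\phi_0(x)\notin\Omega_{L/2}$. Then $\Fb$ vanishes in the ball of
radius $L/8-1$ about $\phi_0(x)$. Since $|\sigma'|\le1$ and
$|\sigma-\sigma_0|\le1$, formula \eqref{6:fold} shows that
$\tilde\Fb$ vanishes in the ball of the same radius about $x$. By
Lemma~\ref{2:local}, both terms in $\delta(x)$ equal
$\varrho^\circ(f)+O(L^{-k})$.

Thus the right-hand side of \eqref{6:basic} is $O(L^{n-k})$. We choose
$k>n$ and let $L\to\infty$.
\end{proof}

Integrating \eqref{6:heat} in $t$ against a non-negative weight, one
obtains the paramagnetic inequality for the spinor determinant, in any
dimension and for any proper time regularization given by such a
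weight.

\subsection{Sharpness}

Let $n=2$, $r=1$, and let $F_{12}=\Bb>0$ be constant. The spectrum
consists of the Landau levels $2q\Bb$, and
\[
\varrho(f)=\frac{\Bb}{2\pi}\Big(f(0)+2\sum_{q\ge1}f(2q\Bb)\Big),\qquad
\varrho^\circ(f)=\frac1{2\pi}\int_0^\infty f(\mu)\,d\mu .
\]
The first expression is the trapezoidal sum for the second one. So
$\varrho(f_\lambda)=\varrho^\circ(f_\lambda)$ whenever $\lambda$ is a
Landau level, and \eqref{6:count} is an equality for $\lambda=2\Bb$.

For $f(\mu)=(2\Bb-\mu)_+^\alpha$ we find
$\varrho(f)/\varrho^\circ(f)=(1+\alpha)/2$. Hence the paramagnetic
inequality fails for Riesz means of any order $\alpha<1$.

The strength of the spin term cannot be reduced either. If this term
in \eqref{2:Pauli} is multiplied by $\kappa\in[0,1)$, the spectrum
begins at $(1-\kappa)\Bb>0$, and the inequality fails for $f_\lambda$
with small $\lambda$. Finally, by \cite{ASi}, the comparison does not
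extend to operators with a general electric potential.

\section{Proofs of technical lemmas}

\begin{proof}[Proof of Lemma~\ref{2:local}]
The spin term in \eqref{2:Pauli} is bounded in norm by
$c=n(n-1)b/2$. By the domination theorem for semigroups \cite{HSU},
the kernel of $e^{-t\PF}$ is bounded in norm by $e^{ct}$ times the
free scalar heat kernel. Hence
\[
\int e^{-t\mu}\,d\varrho_{\Ab,x}(\mu)\le rs\,e^{ct}(4\pi t)^{-n/2}.
\]
Taking $t=1/\lambda$, we get
$\varrho_{\Ab,x}([0,\lambda])\le C\lambda^{n/2}$ for $\lambda\ge1$.
This proves part (1).

For part (2), write $f(\PF)=g(\DF)$, where $g(u)=f(u^2)$ is an even
Schwartz function. Let $\chi\in C_0^\infty(-\frac12,\frac12)$ be even
and equal to $1$ near zero. We split $g=g_1+g_2$, where
$\hat g_1(t)=\chi(t/\rho)\hat g(t)$. Both functions are even.

The operator $g_1(\DF)$ is a superposition of $e^{it\DF}$ with
$|t|\le\rho/2$. Since the speed of propagation is $1$, its action on
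functions supported within distance $\rho/2$ of $x$ depends only on
the potential in the ball of radius $\rho$. So the trace of its kernel
at $(x,x)$ is the same for $\Ab$ and $\Ab'$.

The function $\hat g_2(t)=(1-\chi(t/\rho))\hat g(t)$ is
$O(\rho^{-k})$ in every Schwartz seminorm. Therefore
$|g_2(u)|\le C_k\rho^{-k}(1+u^2)^{-n}$. By part (1), the contribution
of $g_2$ is $O(\rho^{-k})$ for each of the two potentials.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{5:trunc}]
We have $\DF(\xi)=\DF^\circ(\xi)-V$, where $V=\sum\gamma_jA_j$. The
operator $\DF^\circ(\xi)$ commutes with $E_Z$, and
$\|\DF^\circ(\xi)u\|=\|(-i\nabla+\xi)u\|$. Put $a=\sup\|V(x)\|$.

Let $u_1,\dots,u_J$ be orthonormal eigenvectors of $E_Z\DF(\xi)E_Z$ in
the range of $E_Z$, corresponding to all the eigenvalues $\mu_i$ with
$\mu_i^2\le\lambda$. Then $T(\xi,Z)=\sum(\lambda-\mu_i^2)$. For $u$ in
the span of these vectors,
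\begin{equation}\label{7:H1}
\|(-i\nabla+\xi)u\|\le(\sqrt\lambda+a)\|u\| .
\end{equation}
By the variational principle,
\[
J\le rs\,\#\{l\in Z:\ |hl+\xi|\le\sqrt\lambda+a\}.
\]
We choose $p_0$ so that $Z_{p_0}$ contains all such $l$ for all
$\xi\in\Bc$. Then $J\le rs(2p_0+1)^n$, and $J=0$ if
$Z\cap Z_{p_0}=\emptyset$. This proves part (1).

Now let $Z\supset Z_p$. Since
$\DF(\xi)u_i=\mu_iu_i-(1-E_Z)Vu_i$ and the two terms are orthogonal,
\[
\|\DF(\xi)u_i\|^2=\mu_i^2+\|(1-E_Z)Vu_i\|^2 .
\]
By \eqref{7:H1} and the smoothness of $V$,
\[
\|(1-E_Z)Vu_i\|\le(hp)^{-1}\|\nabla(Vu_i)\|\le C_1p^{-1}.
\]
Consequently,
\[
T(\xi,Z)\le\sum_{i=1}^J\big(\lambda-\|\DF(\xi)u_i\|^2\big)
+JC_1^2p^{-2}.
\]
The vectors $u_i$ are orthonormal, so the last sum does not exceed
$\Tr(\lambda-\PF(\xi))_+$. This proves part (2).
\end{proof}

\end{document}
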